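\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{{\bf A}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\kk}{{\bf k}}
\newcommand{\nn}{{\bf n}}
\newcommand{\mm}{{\bf m}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Ql}{{\mathbb Q}_\ell}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Fourier coefficients of automorphic forms on symplectic groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

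\begin{abstract}
We estimate the Siegel Fourier coefficients of square integrable automorphic functions on $Sp_{2n}$ over a function field with a large constant field of odd order. For quadratic forms on semistable bundles, we improve Hecke's bound by the factor $D^{-(n+1)/8+\epsilon}$, where $D$ is the size of the discriminant. An example shows that, for even $n$, the exponent cannot exceed $(n+2)/8$. Thus the best exponent is $n/8+O(1)$, half of the one in the Resnikoff--Salda\~na conjecture. For cusp forms we deduce the exponent $(n+1)/24-\epsilon$ at all nonsingular quadratic forms.
\end{abstract}

\maketitle

\section{Introduction}
The study of the size of Fourier coefficients of cusp forms goes back to Hecke. Let $\sum_T c(T)e^{2\pi i\tr(TZ)}$ be a Siegel cusp form of degree $n$ and weight $k$. One looks for the largest $\delta$ such that, for all $\epsilon>0$,
\begin{equation}\label{int1}
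c(T)\ll_\epsilon(\det T)^{k/2-\delta+\epsilon}.
\end{equation}
Hecke's argument gives $\delta=0$. Resnikoff and Salda\~na \cite{R-S} conjectured $\delta=(n+1)/4$, which amounts to square root cancellation. This fails for Saito--Kurokawa lifts. See \cite{I-K} for estimates for Ikeda lifts.

For $n=2$, Kitaoka \cite{Ki} obtained $\delta=1/4$, Kohnen \cite{Ko} obtained $13/36$, and recently Wang and Yi \cite{W-Y} obtained $5/12$. For general $n$, the standard result is that of B\"ocherer and Kohnen \cite{B-K} (see also \cite{Br}). For $k>n+1$ it gives
$$
\delta=\frac1{2n}+\Big(1-\frac1n\Big)\Big(4(n-1)+4\Big[\frac{n-1}2\Big]+\frac2{n+2}\Big)^{-1},
$$
which tends to zero as $n$ grows. This leaves the question of the true size of $\delta$ in large degree.

In this paper we study this question over function fields. There the case of cusp forms with $n=1$ is settled by Drinfeld's theorem \cite{Dr}, and the Hecke eigenvalues of everywhere unramified cusp forms are now well understood \cite{G-L-R}. For $n\ge2$, however, the Siegel Fourier coefficients are not Eulerian, and bounds for eigenvalues do not control them.

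Let $F$ be the function field of a smooth, projective, geometrically connected curve $C$ over $\Fq$, with $q$ odd. Let $\A$ be its ring of Adeles, and let $G=Sp_{2n}$. For a symmetric matrix $X$ and for $a\in GL_n$, put
$$
\nn(X)=\begin{pmatrix}I_n&X\\&I_n\end{pmatrix},\qquad
\bar\nn(X)=\begin{pmatrix}I_n&\\X&I_n\end{pmatrix},\qquad
\mm(a)=\begin{pmatrix}a&\\&{}^ta^{-1}\end{pmatrix}.
$$
Fix a nontrivial character $\psi$ of $\Fq$. Let $\fN$ be an effective divisor on $C$, and let $K(\fN)\subset G(\A)$ be the principal congruence subgroup of level $\fN$. The Fourier coefficients of a function $\varphi$ on $G(F)\backslash G(\A)/K(\fN)$ are
\begin{equation}\label{int2}
W_\varphi(T,a)=\int\limits_{Sym_n(F)\backslash Sym_n(\A)}\varphi(\nn(X)\mm(a))\,\psi^{-1}(\Res\tr(TX))\,dX .
\end{equation}
Here $a\in GL_n(\A)$; $T$ is a symmetric matrix of rational differentials on $C$; $\Res$ is the sum over all places of the traces to $\Fq$ of the residues; and $dX$ has total mass one.

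Let $E_a$ be the vector bundle with generic fiber $F^n$ and local lattices $a_v\cO_v^n$, and let $\omega$ be the canonical bundle. The coefficient \eqref{int2} vanishes unless $T$ is a quadratic form on $E_a$ with values in $\omega(\fN)$. Put
$$
d=-2\deg E_a .
$$
Up to an additive constant, $d$ is the degree of the discriminant of such a form. Thus $D=q^d$ plays the role of $\det T$, and \eqref{int1} corresponds to $W_\varphi(T,a)\ll D^{-\delta+\epsilon}$. The number $|End(E_a)|$ of endomorphisms corresponds to $\prod_{i<j}(m_j/m_i)^{1/2}$, where $m_1\le\dots\le m_n$ are the successive minima of $T$. Our main result is

\begin{theorem}\label{th1}
There is a constant $B$, depending only on $n$, with the following property. Fix $F$, $\fN$ and a real number $\kappa$. Let $T$ be nonsingular, and assume that all line subbundles of $E_a$ have degree at most $\kappa$. Then, for all $\varphi\in L^2(G(F)\backslash G(\A)/K(\fN))$,
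\begin{equation}\label{int3}
|W_\varphi(T,a)|\ll B^d\,q^{-\frac{n+1}8d}\,|End(E_a)|^{1/2}\,\|\varphi\|_2 .
\end{equation}
The implied constant depends only on $n$, $F$, $\fN$ and $\kappa$.
\end{theorem}

If $E_a$ is semistable and $d\ge0$, then we may take $\kappa=0$, and $|End(E_a)|\le q^{n^2}$. So for $q\ge B^{1/\epsilon}$ we get $\delta=\frac{n+1}8-\epsilon$, with no condition on the content or the discriminant of $T$. The same holds for bundles of bounded instability, which correspond to forms with comparable successive minima. The coefficient $1/8$ of $n$ is best possible.

\begin{theorem}\label{th2}
Let $F=\Fq(t)$, with $q\ge2n+2$, and let $\fN=0$. Put $\beta_n=\frac{n+2}8$ for even $n$, and $\beta_n=\frac{n+2}8+\frac1{8n}$ for odd $n$. For arbitrarily large $d$, there are a nonsingular $T$, an element $a$ with $E_a$ semistable, and a square integrable $\varphi\ne0$, such that
$$
|W_\varphi(T,a)|\gg 2^{-d}q^{-\beta_nd}\,\|\varphi\|_2 .
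$$
For even $n$, the function $\varphi$ can be taken independent of $d$.
\end{theorem}

For cusp forms we can drop all conditions on $E_a$, at the cost of a smaller exponent.

\begin{theorem}\label{th3}
Let $\varphi$ be a cusp form on $G(\A)$. For all nonsingular $T$ and all $a$,
$$
|W_\varphi(T,a)|\ll_\varphi B^{d/3}q^{-\frac{n+1}{24}d}.
$$
\end{theorem}

We point out what is not proved here. The method does not apply to number fields, and the upper bounds are nontrivial only when $q$ is large in terms of $n$. The function in Theorem \ref{th2} is not cuspidal, so a larger exponent may hold for cusp forms. We do not expect Theorem \ref{th3} to be sharp.

The proof of Theorem \ref{th1} uses no Hecke operators. We write \eqref{int2} in terms of exponential sums over the varieties of extensions of $E_a^\vee$ by $E_a$ with a given middle term. The critical points of these sums, including those on the boundary, are Higgs fields whose lower left block is $T$. We bound the dimension of the space of such Higgs fields by degenerating it to the variety of symmetric matrices of square zero over a truncated power series ring.

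The relation between Whittaker coefficients and Higgs fields is familiar in the geometric Langlands program; see \cite{N-T}, \cite{F-R}. Sawin \cite{S} bounded values of automorphic forms on $GL_2$, for large $q$, through the fibers of a singular support, and our estimate is of the same kind. The Lefschetz argument that we use is a variant of those of Katz \cite{K1} and Skorobogatov \cite{Sk} for singular hyperplane sections.

Section \ref{prel} contains the preliminaries. We bound the space of Higgs fields in Section \ref{higgs}, and prove Theorem \ref{th1} in Section \ref{main}. Theorems \ref{th2} and \ref{th3} are proved in the last two sections.

\section{Notations and Preliminaries}\label{prel}
\subsection{General Notations}\label{gen}
The constants in $O(1)$ and $\ll$ may depend on $n$, $F$, $\fN$ and $\kappa$. We denote by $\kk$ an algebraic closure of $\Fq$, by $g_C$ the genus of $C$, and by $\ell$ a prime not dividing $q$. Put $R=\kk[[u]]$.

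A cone is a closed subset of a finite dimensional vector space over $\kk$, defined by homogeneous equations of positive degree. We use two facts, both seen by projectivizing. Adding one homogeneous equation lowers the dimension of a cone by at most one. In an algebraic family of cones, the dimension is upper semicontinuous.

\subsection{Reduction Theory}\label{red}
Fix an Idele $\varpi$ with $|\varpi|=q^{-1}$. Let $H$ be $GL_n$ or $G$, and let $A_H$ be the group of diagonal matrices in $H(\A)$ whose entries are powers of $\varpi$. By reduction theory \cite{H1}, there is a compact set $\Omega_H$ such that
\begin{equation}\label{red1}
H(\A)=H(F)A_H\Omega_H .
\end{equation}
For $\gamma\in GL_n(F)$ and $a,w\in GL_n(\A)$, a change of variables in \eqref{int2} gives
\begin{equation}\label{red2}
W_\varphi(T,\gamma aw)=W_{\varphi'}({}^t\gamma T\gamma,a),\qquad \varphi'(g)=\varphi(g\mm(w)).
\end{equation}
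When $w$ lies in a fixed compact set, $\varphi'$ has a fixed level, and $E_a(-D_0)\subset E_{aw}\subset E_a(D_0)$ for a fixed divisor $D_0$. So passing from $\gamma aw$ to $a$ changes $d$, $\kappa$ and $\dim End(E_a)$ by $O(1)$. Hence, after enlarging $\fN$, we may assume in Theorem \ref{th1} that
\begin{equation}\label{red3}
a=\diag(\varpi^{b_1},\dots,\varpi^{b_n}),\qquad 0\le b_1\le\dots\le b_n,\qquad n\mid b_i .
\end{equation}
Indeed, the hypothesis on line subbundles bounds the $b_i$ from below, and a permutation or a bounded change of the $b_i$ can be absorbed in $\gamma$ and $w$.

We keep \eqref{red3} until the end of Section \ref{main}. Thus $E=E_a$ is a direct sum of line bundles $L_i$ of degrees $-b_i$, and $d=2\sum b_i$. Put
$$
h=\sum_{i<j}(b_j-b_i),\qquad V=H^1(C,S^2E(-\fN)),\qquad N=\dim V .
$$
By the Riemann--Roch theorem,
\begin{equation}\label{red4}
\dim End(E)=h+O(1),\qquad N=\tfrac{n+1}2\,d+O(1).
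\end{equation}
By Serre duality, $V^*=H^0(C,S^2E^\vee\otimes\omega(\fN))$. We may assume that $T\in V^*$.

\subsection{Results from \'Etale Cohomology}\label{coh}
Let $Y$ be a separated scheme of finite type over $\Fq$. By \cite{D}, Theorem 3.3.1, the eigenvalues of Frobenius on $H^j_c(Y_\kk,\Ql)$ have absolute value at most $q^{j/2}$. If $Y$ is defined in affine $m$-space by $r$ equations of degree at most two, then by \cite{K2}, Theorem 12,
\begin{equation}\label{coh1}
\sum_j\dim H^j_c(Y_\kk,\Ql)\le3\cdot4^{m+r}.
\end{equation}

Let $i:\cI\to\cX$ be an effective Cartier divisor on a variety over $\kk$, and let $\cF$ be a constructible $\Ql$-complex on $\cX$. The class of $\cI$ is a morphism $i_*\Ql(-1)[-2]\to\Ql$. Tensoring with $\cF$, we get the Gysin morphism $i_*i^*\cF(-1)[-2]\to\cF$. It commutes with any pullback under which $\cI$ remains a Cartier divisor. We say that $\cF$ is {\sl transverse} to $\cI$ if the adjoint morphism $i^*\cF(-1)[-2]\to i^!\cF$ is an isomorphism.

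This condition is local in the smooth topology. By relative purity (\cite{SGA4}, XVI, Section 3), it holds when $\cF$ is a pullback under a morphism $\Psi$ such that both $\Psi$ and $\Psi|_\cI$ are smooth. Passing to an atlas, we may allow the target of $\Psi$ to be an algebraic stack.

\begin{lemma}\label{lem1}
Let $p:\cX\to\cS$ be a proper morphism of varieties over $\kk$, such that $\cX-\cI$ is affine over $\cS$. Assume that $\cF$ is transverse to $\cI$, lies in degrees $\le\beta$, and has support of dimension $\le\delta$. Then, for $s\in\cS(\kk)$ and $j\ge\beta+\delta+2$, the Gysin map
$$
H^{j-2}(\cI_s,\cF)(-1)\longrightarrow H^j(\cX_s,\cF)
$$
is an isomorphism.
\end{lemma}
\begin{proof}
Let $p'$ be the restriction of $p$ to $\cX-\cI$. By transversality, we have an exact triangle
$$
Rp_*i_*i^*\cF(-1)[-2]\longrightarrow Rp_*\cF\longrightarrow Rp'_*\cF .
$$
Since $p'$ is affine, Artin's vanishing theorem (\cite{SGA4}, XIV, Theorem 3.1) gives $R^jp'_*\cF=0$ for $j>\beta+\delta$. Now take stalks at $s$ and use proper base change.
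\end{proof}

\subsection{The Lemma on Matrices of Square Zero}\label{sq}
For a nonsingular $S\in Sym_n(R)$, let
$$
J(S)=\{\varepsilon\in Sym_n(\kk((u)))/Sym_n(R)\ :\ \varepsilon S\in Mat_n(R),\ \ \varepsilon S\varepsilon\in Mat_n(R)\}.
$$
The first condition bounds the order of the pole of $\varepsilon$ by the valuation of $\det S$, so $J(S)$ is a cone.

\begin{lemma}\label{lem2}
If $\det S$ has valuation $nm$, where $m$ is an integer, then $\dim J(S)\le\frac{n(n+1)}4m$.
\end{lemma}
\begin{proof}
For $g\in GL_n(R)$ we have $J({}^tgSg)\cong J(S)$. So we may assume that $S=\diag(u^{d_1},\dots,u^{d_n})$. Suppose that $d_j-d_i\ge2$ for some $i,j$. Let $S_t$ be obtained from $S$ by replacing the block $\diag(u^{d_i},u^{d_j})$ with
$$
u^{d_i}\begin{pmatrix}t&u^r\\u^r&0\end{pmatrix}\quad\text{if } d_j-d_i=2r,\qquad
u^{d_i}\begin{pmatrix}u+t^2&tu^r\\tu^r&u^{2r}\end{pmatrix}\quad\text{if } d_j-d_i=2r+1 .
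$$
For $t\in\kk^*$, $S_t$ is equivalent to $S$. By semicontinuity, $\dim J(S)\le\dim J(S_0)$. The exponents of $S_0$ have the same sum as those of $S$, and a smaller sum of squares. Repeating this step, we reach $S=u^mI_n$.

Put $R_m=R/u^mR$. Multiplication by $u^m$ identifies $J(u^mI_n)$ with
$$
J_{n,m}=\{e\in Sym_n(R_m)\ :\ e^2=0\}.
$$
We bound its dimension by induction on $n$, the cases $n=0$ and $m=0$ being trivial.

First consider the set $J^*_{n,m}$ of $e\in J_{n,m}$ which are nonzero modulo $u$. It is covered by finitely many open sets, on each of which ${}^tvev$ is a unit for a fixed $v\in\kk^n$. On such a set, put $w=ev$. Then ${}^tww=0$, and ${}^tvw$ is a unit. This is impossible if $n=1$. If $n\ge2$, such vectors $w$ form a variety of dimension at most $(n-1)m$, because the quadric ${}^tww=0$ is smooth away from the origin.

Fix $w$. The vectors $v,w$ span a unimodular plane, and its orthogonal complement has an orthonormal basis over $R_m$. Since $ew=0$, the symmetric matrix
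$$
e-({}^tvw)^{-1}\,w\,{}^tw
$$
kills $v$ and $w$ and has square zero. It is therefore given by an element of $J_{n-2,m}$. Hence
\begin{equation}\label{sq1}
\dim J^*_{n,m}\le(n-1)m+\frac{(n-2)(n-1)}4m\le\frac{n(n+1)}4m .
\end{equation}

Now let $\rho=n(n+1)/2$. The matrices divisible by $u^{\lceil m/2\rceil}$ form a space of dimension at most $\rho m/2$. Any other element of $J_{n,m}$ is $u^re'$, where $2r<m$, the matrix $e'$ is determined modulo $u^{m-r}$, and its reduction modulo $u^{m-2r}$ lies in $J^*_{n,m-2r}$. By \eqref{sq1}, these elements form a set of dimension at most $\rho r+\rho(m-2r)/2=\rho m/2$.
\end{proof}

\section{Higgs fields with a given lower left block}\label{higgs}
Let $\cM$ be the stack of symplectic bundles of rank $2n$ on $C$, with a symplectic trivialization on $\fN$. It is a smooth algebraic stack of dimension $(g_C-1+\deg\fN)\dim G$. Its groupoid of $\Fq$-points is $G(F)\backslash G(\A)/K(\fN)$. The tangent space at $\cV$ is $H^1(C,\mathfrak{sp}(\cV)(-\fN))$. By the trace form and Serre duality, the cotangent space is the space of Higgs fields $H^0(C,\mathfrak{sp}(\cV)\otimes\omega(\fN))$.

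The point $\mm(a)$ corresponds to $\cV_0=E\oplus E^\vee$. Let $x$ be a closed point outside $\fN$. Every class $e\in V$ is represented by a polar part of $S^2E$ at $x$, which we also denote by $e$. Let $\cV_e$ be the bundle which agrees with $\cV_0$ away from $x$, and whose lattice at $x$ is the image under $\nn(e)$ of the lattice of $\cV_0$.

Two representatives of one class, possibly at different points, differ by the polar parts of a rational section $X$ of $S^2E$ vanishing on $\fN$. Then $\nn(X)$ is an isomorphism between the two bundles. The representatives and $X$ can be chosen to depend linearly on the class. So $e\mapsto\cV_e$ is a morphism $V\to\cM$, well defined up to isomorphism. After extending scalars to $\kk$, it can be described using any point of $C(\kk)$ outside $\fN$.

For the rest of this section we work over $\kk$. Fix $x\in C(\kk)$, outside $\fN$, at which $T$ is nondegenerate. Choose a local coordinate $z$ at $x$, trivialize the $L_i$ near $x$, and trivialize $\omega$ by $dz$. Then
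$$
T=T_0+T_1z+\cdots,\qquad\det T_0\ne0 .
$$
Put $u=z^{-1}$ and $c_0=2g_C+\deg\fN$. For a line bundle $L$ of degree $b\ge0$, the Riemann--Roch theorem gives the following.
\begin{enumerate}
\item[(a)] The polar parts $u^l$, $1\le l\le b+c_0$, span $H^1(C,L^{-1}(-\fN))$.
\item[(b)] For $1\le l\le b-c_0$, some section of $L(-\fN)$ vanishes at $x$ to order exactly $l-1$.
\end{enumerate}
By (a), we may identify $V$ with a subspace of the space $V^+$ of symmetric matrices $e=\sum_{l\ge1}e_lu^l$ whose $(i,j)$ entry has degree at most $b_i+b_j+c_0$ in $u$.

A Higgs field on $\cV_e$ is a section
$$
\theta=\begin{pmatrix}A&Q\\T'&-{}^tA\end{pmatrix}
$$
of $\mathfrak{sp}(\cV_0)\otimes\omega(\fN)$ over $C-\{x\}$, such that
\begin{equation}\label{hig1}
\nn(-e)\,\theta\,\nn(e)=\begin{pmatrix}A-eT'&Q+Ae+e\,{}^tA-eT'e\\T'&T'e-{}^tA\end{pmatrix}
\end{equation}
is regular at $x$. In particular, $T'\in V^*$. A tangent vector $e'\in V$ moves the lattice at $x$ by $\left(\begin{smallmatrix}0&e'\\0&0\end{smallmatrix}\right)$, and so it pairs with $\theta$ to give $\Res_x\tr(T'e')$. Thus the pullback of the covector $\theta$ to $V$ is $T'$.

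Let $\Theta$ be the variety of pairs $(e,\theta)$, where $e\in V$ and $\theta$ is a Higgs field on $\cV_e$ with $T'=T$. We prove

\begin{theorem}\label{th4}
We have $\dim\Theta\le\frac{n+1}4d+h+O(1)$.
\end{theorem}
\begin{proof}
Put $A'=A-eT$. By \eqref{hig1}, the conditions defining $\Theta$ are that $A'$ and $Q+eTe+A'e+e\,{}^tA'$ are regular at $x$. For global sections $\sigma$ of $\mathcal End(E)(-\fN)$ and $s$ of $S^2E^\vee(-\fN)$, the differentials $\tr(\sigma A)$ and $\tr(sQ)$ are regular away from $x$. The residue theorem gives
\begin{equation}\label{hig2}
\Res_x\tr(\sigma eT)=0,\qquad\Res_x\tr\big(s(eTe+A'e+e\,{}^tA')\big)=0 .
\end{equation}

We first eliminate $Q$ and $A$. Let $\mathcal P$ be the vector space of pairs $(e,A)$ for which $A'$ is regular at $x$. The equations \eqref{hig2} define a cone $\Theta'\subset\mathcal P$. A pair $(e,A)$ determines $Q$ up to $H^0(C,S^2E\otimes\omega(\fN))$, which has dimension $O(1)$. Hence $\dim\Theta\le\dim\Theta'+O(1)$.

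The kernel of the projection $\mathcal P\to V$ is $H^0(C,\mathcal End(E)\otimes\omega(\fN))$, of dimension $h+O(1)$. Intersect $\Theta'$ with a linear complement to this kernel. On the complement, $A'$ is a linear function of $e$, with values in $Mat_n(\kk[[z]])$. Extend it linearly to $V^+$. With this function in place of $A'$, the equations \eqref{hig2} define a cone $\Theta_1\subset V^+$, and
\begin{equation}\label{hig3}
\dim\Theta\le\dim\Theta_1+h+O(1).
\end{equation}

Next we degenerate $\Theta_1$. Give the entries of $e_l$ the weight $l$. For $1\le l\le b_i-b_j-c_0$, use (b) to choose $\sigma$ whose only nonzero entry is in the position $(j,i)$ and has order $l-1$ at $x$. All monomials in $\Res_x\tr(\sigma eT)$ have weight at least $l$. Up to a nonzero scalar, the part of weight $l$ is the coefficient of $u^l$ in $(eT_0)_{ij}$.

Similarly, for $1\le l\le b_i+b_j-c_0$, choose $s$ whose only nonzero entries are in the positions $(i,j)$, $(j,i)$ and have order $l-1$ at $x$. All monomials in $\Res_x\tr(seTe)$ have weight at least $l$. Up to a nonzero scalar, the part of weight $l$ is the coefficient of $u^l$ in $(eT_0e)_{ij}$. The terms involving $A'$ have weight at least $l+1$. Indeed, since $A'$ is regular, each of them is the product of an entry of $e_{l'}$, with $l'\ge l$, and a linear form in $e$.

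In each of the chosen equations, substitute $t^{l'}e_{l'}$ for $e_{l'}$, for all $l'$, and divide by $t^l$. We obtain a family of cones over the $t$-line. The fibers over $t\ne0$ are isomorphic to each other, and the fiber over $t=1$ contains $\Theta_1$. The fiber over $t=0$ is defined by the parts of weight $l$ found above. Its dimension is at least $\dim\Theta_1$. Adding $O(1)$ homogeneous equations to it, we obtain the cone $\Theta_0$ of all $e\in V^+$ such that
$$
\deg_ue_{ij}<b_i+b_j,\qquad(eT_0)_{ij}\in u^{b_i-b_j}R,\qquad(eT_0e)_{ij}\in u^{b_i+b_j}R .
$$
Thus $\dim\Theta_1\le\dim\Theta_0+O(1)$.

Finally, let $\Delta=\diag(u^{b_1},\dots,u^{b_n})$ and $S=\Delta T_0\Delta$. The three conditions above show that $e\mapsto\Delta^{-1}e\Delta^{-1}$ is an injection of $\Theta_0$ into $J(S)$. The valuation of $\det S$ is $d$, which is divisible by $n$. By Lemma \ref{lem2}, $\dim\Theta_0\le\frac{n+1}4d$. Together with \eqref{hig3}, this proves the theorem.
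\end{proof}

\section{Proof of Theorem \ref{th1}}\label{main}
\subsection{The Exponential Sums}
The integrand of \eqref{int2} depends only on the class of $X$ in $V$. Therefore
\begin{equation}\label{mai1}
W_\varphi(T,a)=q^{-N}\sum_{e\in V(\Fq)}\varphi(\cV_e)\psi^{-1}(\langle T,e\rangle).
\end{equation}
Let $y\in\cM(\Fq)$ be one of the bundles in this sum. Let $\alpha=\alpha(y)$ be the dimension of its group scheme of automorphisms, and let $\Gamma_y$ be the group of $\Fq$-points of that scheme. Let $Y=V\times_\cM y$ be the scheme of pairs $(e,\gamma)$, where $\gamma:\cV_e\to y$ is an isomorphism. For $c\in\Fq$, let $Y_c\subset Y$ be defined by $\langle T,e\rangle=c$. Grouping the terms of \eqref{mai1} by isomorphism classes, we get
\begin{equation}\label{mai2}
W_\varphi(T,a)=q^{-N}\sum_y\frac{\varphi(y)}{|\Gamma_y|}\,\Sigma_y,\qquad
\Sigma_y=\sum_{c\in\Fq}\psi^{-1}(c)\,|Y_c(\Fq)| .
\end{equation}

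\begin{lemma}\label{lem3}
There is a constant $c_1$, depending only on $n$, such that each of $Y$, $Y_c$ is defined by at most $c_1d+O(1)$ equations of degree at most two, in at most $c_1d+O(1)$ variables. In particular, $\alpha\le c_1d+O(1)$. The number of classes $y$ in \eqref{mai2} is $\ll(1+d)^n$.
\end{lemma}
\begin{proof}
Fix a closed point $v$ outside $\fN$, independently of $T$ and $a$. Let $r$ be the least integer with $r\deg v\ge d+c_0$. Since $b_i+b_j\le d$, we have $H^1(C,S^2E(rv-\fN))=0$. So we can represent the classes in $V$, linearly, by local sections at $v$ with a pole of order at most $r$.

Write $y=\cV_{e'}$. An isomorphism $\cV_e\to\cV_{e'}$ is a global section $\gamma$ of $\mathcal End(\cV_0)(2rv)$ which preserves the symplectic form, is congruent to $1$ modulo $\fN$, and is such that $\nn(-e')\gamma\nn(e)$ is regular at $v$. The first condition is a quadratic equation with values in $H^0(C,\cV_0^\vee\otimes\cV_0^\vee(4rv))$. The second consists of $O(1)$ linear equations. The third has degree at most two in $(e,\gamma)$, and takes values in the space of polar parts of order at most $4r$ at $v$. Since $r\deg v=d+O(1)$ and $b_n\le d/2$, the first assertion follows. The fiber of $Y$ over $e'$ is the group of automorphisms of $y$, and this bounds $\alpha$.

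The bundle $y$ is filtered by line bundles of degrees $\pm b_i$, so its line subbundles have degree at most $d$. Hence, in the decomposition \eqref{red1} of $y$, the exponents of $\varpi$ have absolute value at most $d+O(1)$. The set $\Omega_GK(\fN)/K(\fN)$ is finite, and the last assertion follows.
\end{proof}

\subsection{The Estimate for the Exponential Sums}
We now prove

\begin{theorem}\label{th5}
There is a constant $B_1$, depending only on $n$, such that
$$
|\Sigma_y|^2\ll B_1^d\,q^{N+\frac{n+1}4d+h+\alpha}.
$$
\end{theorem}
\begin{proof}
We have
\begin{equation}\label{mai3}
\Sigma_y=\sum_{c\ne0}(\psi^{-1}(c)-1)\big(|Y_c(\Fq)|-q^{-1}|Y(\Fq)|\big).
\end{equation}
Fix $c\in\Fq^*$. We will compare the cohomology of $Y$ with that of $Y_c$, by deforming $(E,T)$ until Lemma \ref{lem1} applies. We work over $\kk$, with the point $x$ of Section \ref{higgs}.

{\sl Step 1. A smooth map to $\cM$.} Choose a smooth affine variety $\Xi$ with a point $0$, and a family $E_\xi$, $\xi\in\Xi$, of vector bundles trivialized on $\fN$, such that $E_0=E$ and the Kodaira--Spencer map $T_0\Xi\to H^1(C,\mathcal End(E)(-\fN))$ is bijective. Such a family is obtained by slicing an atlas of the smooth stack of these bundles. We have $\dim\Xi=h+O(1)$. After shrinking $\Xi$, we extend the trivialization of $E$ on the formal neighborhood of $x$ to the family. Let $\bar V$ be a space of polar parts at $x$ which maps isomorphically onto $H^1(C,S^2E^\vee(-\fN))$. Its dimension is $O(1)$. Define
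$$
\Phi:\Xi\times V\times\bar V\longrightarrow\cM
$$
by letting $\Phi(\xi,e,\bar e)$ be the modification of $E_\xi\oplus E_\xi^\vee$ at $x$ by $\nn(e)\bar\nn(\bar e)$. Thus $\Phi(0,e,0)=\cV_e$.

Conjugation by $\diag(\lambda I_n,I_n)$ is an action of ${\mathbb G}_m$ on $G$. It induces an action on $\cM$, and
\begin{equation}\label{mai4}
\lambda\cdot\Phi(\xi,e,\bar e)\cong\Phi(\xi,\lambda e,\lambda^{-1}\bar e).
\end{equation}
Since $\mathfrak{sp}(\cV_0)=\mathcal End(E)\oplus S^2E\oplus S^2E^\vee$, the differential of $\Phi$ at $(0,0,0)$ is bijective. So $\Phi$ is smooth there. Its smooth locus is open and, by \eqref{mai4}, stable under ${\mathbb G}_m$. Hence $\Phi$ is smooth at all points $(0,e,0)$.

For a Higgs field $\theta$ on $\cV_e$, let $\partial\theta\in T_0^*\Xi$ be the first component of $\Phi^*\theta$ at $(0,e,0)$. The second component is the lower left block of $\theta$, as we saw in Section \ref{higgs}.

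{\sl Step 2. A slice.} The cotangent space of $\Xi\times V^*$ at $\zeta_0=(0,T)$ is $T_0^*\Xi\times V$. In it, let $\Lambda$ be the union of $T_0^*\Xi\times\{0\}$ and all scalar multiples of the vectors $(\partial\theta,-e)$, for $(e,\theta)\in\Theta$. The closure of $\Lambda$ is a cone. Let $f$ be its dimension. By Theorem \ref{th4},
\begin{equation}\label{mai5}
f\le\tfrac{n+1}4d+h+O(1).
\end{equation}
A general linear subspace of codimension $f$ meets $\Lambda$ only in $0$. So there is a smooth affine locally closed subvariety $Z\subset\Xi\times V^*$ through $\zeta_0$, of dimension $f$, whose conormal space at $\zeta_0$ meets $\Lambda$ only in $0$. We write its points as $\zeta=(\xi_\zeta,T_\zeta)$.

{\sl Step 3. Compactification.} Let $\widehat\cX$ be the variety of all $(\zeta,\bar e,e,\lambda)\in Z\times\bar V\times V\times{\mathbb A}^1$ with $(e,\lambda)\ne0$. Let ${\mathbb G}_m$ act with the weights $0,-1,1,1$, and put $\cX=\widehat\cX/{\mathbb G}_m$. This is the product of $Z$ with the total space of $\bar V\otimes\cO(-1)$ over ${\mathbb P}={\mathbb P}(V\oplus\kk)$. Define
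$$
p:\cX\longrightarrow\cS=Z\times\big(\bar V\otimes(V\oplus\kk)\big),\qquad p(\zeta,\bar e,e,\lambda)=(\zeta,\bar e\otimes(e,\lambda)).
$$
Then $\cX$ is a closed subvariety of $\cS\times{\mathbb P}$. So $p$ is proper, and its fiber over $s_0=(\zeta_0,0)$ is ${\mathbb P}$. The function
$$
P=\langle T_\zeta,e\rangle-c\lambda
$$
defines divisors $\widehat\cI\subset\widehat\cX$ and $\cI\subset\cX$. Since $\cI$ is cut out by a family of hyperplanes of ${\mathbb P}$, its complement is affine over $\cS$. Consider the equivariant morphism
$$
\Psi:\widehat\cX\longrightarrow\cM\times{\mathbb A}^1,\qquad\Psi(\zeta,\bar e,e,\lambda)=(\Phi(\xi_\zeta,e,\bar e),\lambda).
$$

We claim that $\Psi$ and $\Psi|_{\widehat\cI}$ are smooth at all points $(\zeta_0,0,e,\lambda)$ over $s_0$. Let $(\theta,\mu)$ be a covector at the image of such a point.

Suppose first that $\Psi^*(\theta,\mu)=0$. Then $\mu=0$, the last two components of $\Phi^*\theta$ vanish, and $(\partial\theta,0)$ is conormal to $Z$. By the choice of $Z$, $\partial\theta=0$. Since $\Phi$ is smooth, $\theta=0$. Thus $\Psi$ is smooth at our point.

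Now suppose that the point lies on $\widehat\cI$, and that $\Psi^*(\theta,\mu)=dP$. Comparing the components along $V$, we see that $(e,\theta)\in\Theta$. Comparing the components along $Z$, we see that $(\partial\theta,-e)$ is conormal to $Z$. Hence $e=0$. As $P=0$ and $c\ne0$, also $\lambda=0$, which is excluded. So $dP$ is not in the image of $\Psi^*$, and the claim follows.

The loci where smoothness fails are closed and stable under ${\mathbb G}_m$, and $p$ is proper. Replacing $\cS$ by a neighborhood of $s_0$, we may therefore assume that $\Psi$ and $\Psi|_{\widehat\cI}$ are smooth everywhere.

{\sl Step 4. The Gysin map.} Identify the open set $\cX^0=\{\lambda\ne0\}$ of $\cX$ with the subset $\{\lambda=1\}$ of $\widehat\cX$. It is smooth over $\cM$. Put $\cY=\cX^0\times_\cM y$, let $\pi:\cY\to\cX$ be the projection, and let $\cF=R\pi_!\Ql$. Then
$$
\dim\cY=\dim\cX-\dim\cM=N+f+O(1).
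$$
The nonempty fibers of $\pi$ have dimension $\alpha$. Hence $\cF$ lies in degrees $\le2\alpha$, and its support has dimension $\le\dim\cY-\alpha$.

Define $\iota:{\mathbb G}_m\to\cM\times{\mathbb A}^1$ by $\iota(\lambda)=(\lambda\cdot y,\lambda)$. By \eqref{mai4}, the base change of $\pi$ to $\widehat\cX$ is the base change of $\iota$ along $\Psi$. So the pullback of $\cF$ to $\widehat\cX$ is $\Psi^*R\iota_!\Ql$. By Step 3 and Section \ref{coh}, $\cF$ is transverse to $\cI$.

The fibers of $\cY$ and of $\pi^{-1}(\cI)$ over $s_0$ are $Y_\kk$ and $Y_{c,\kk}$. Lemma \ref{lem1} now shows that the Gysin map
$$
H_c^{j-2}(Y_{c,\kk},\Ql)(-1)\longrightarrow H_c^j(Y_\kk,\Ql)
$$
is an isomorphism for $j\ge\dim\cY+\alpha+2$. This map depends only on the morphism $Y\to{\mathbb P}$ and on the hyperplane $\langle T,e\rangle=c\lambda$. Both are defined over $\Fq$, so the map commutes with Frobenius.

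In the trace formula for $q|Y_c(\Fq)|-|Y(\Fq)|$, the terms with $j\ge\dim\cY+\alpha+2$ therefore cancel. We bound the others by Deligne's theorem, \eqref{coh1} and Lemma \ref{lem3}. This gives
$$
\big|\,q|Y_c(\Fq)|-|Y(\Fq)|\,\big|\ll4^{2c_1d}\,q^{(N+f+\alpha)/2}.
$$
The theorem follows from \eqref{mai3} and \eqref{mai5}.
\end{proof}

\subsection{Conclusion of the Proof}
Give $K(\fN)$ measure one. Then $\|\varphi\|_2^2$ is the sum of $|\varphi(y)|^2/|\Gamma_y|$ over all classes in $\cM(\Fq)$. An affine algebraic group of dimension $\alpha$ over $\Fq$ has at least $(q-1)^\alpha$ rational points. By Lemma \ref{lem3},
$$
q^\alpha/|\Gamma_y|\le(3/2)^\alpha\ll(3/2)^{c_1d}.
$$
Apply the Cauchy--Schwarz inequality to \eqref{mai2}, and use Theorem \ref{th5} and Lemma \ref{lem3}. We get
$$
|W_\varphi(T,a)|^2\le q^{-2N}\|\varphi\|_2^2\sum_y\frac{|\Sigma_y|^2}{|\Gamma_y|}
\ll(1+d)^n(3/2)^{c_1d}B_1^d\,q^{-N+\frac{n+1}4d+h}\,\|\varphi\|_2^2 .
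$$
In view of \eqref{red4}, this is \eqref{int3}.\qed

\section{An example: the theta series of a split form}\label{theta}
In this section we prove Theorem \ref{th2}. Thus $C={\mathbb P}^1$ and $\fN=0$. Put $r=\lceil n/2\rceil$, so that $\beta_n=\frac{r(n+1-r)}{2n}$. For $l\ge1$, choose $a$, supported at infinity, with $E=E_a=\cO(-l-2)^n$. Then $d=2n(l+2)$. Define
$$
\varphi(\cV)=|H^0(C,\cV)|^r .
$$
When $n$ is odd, we set $\varphi$ equal to zero on the bundles which have a line subbundle of degree greater than $l+2$. This does not affect its values on the bundles $\cV_e$.

The symplectic bundles on ${\mathbb P}^1$ are the sums $\bigoplus_i(\cO(k_i)\oplus\cO(-k_i))$, with $k_1\ge\dots\ge k_n\ge k_{n+1}=0$. Such a bundle has $\ll q^{\sum k_i}$ sections and $\gg q^{\sum2(n+1-i)k_i}$ automorphisms. By partial summation, its contribution to $\|\varphi\|_2^2$ is
$$
\ll\prod_{j=1}^nq^{\,j(2r-2n+j-1)(k_j-k_{j+1})}.
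$$
The number $2r-2n+j-1$ is negative, except when $n$ is odd and $j=n$, in which case it is zero. Hence $\|\varphi\|_2^2\ll1$ for even $n$, and $\|\varphi\|_2^2\ll d$ for odd $n$.

The space $H^0(C,\cV_e)$ is the kernel of $e:H^0(C,E^\vee)\to H^1(C,E)$, and the dual of $H^1(C,E)$ is $H^0(C,E^\vee\otimes\omega)$. By orthogonality of characters,
$$
\varphi(\cV_e)=q^{-rn(l+1)}\sum_{M}\psi\big(\langle{}^tMHM\,dt,e\rangle\big),\qquad
H=\frac12\begin{pmatrix}0&I_r\\I_r&0\end{pmatrix}.
$$
Here $M$ runs over the matrices in $Mat_{2r\times n}(\Fq[t])$ whose first $r$ rows have degree at most $l+2$, and whose last $r$ rows have degree at most $l$. By \eqref{mai1},
\begin{equation}\label{the1}
W_\varphi(T,a)=q^{-rn(l+1)}\,|\{M\ :\ {}^tMHM\,dt=T\}| .
\end{equation}

Fix $M_0\in Mat_{2r\times n}(\Fq)$ with ${}^tM_0HM_0$ invertible, and take $T=t^l\,{}^tM_0HM_0\,dt$. Consider the pairs $(X,X')$ of skew-symmetric matrices in $Mat_r(\Fq)$ with $\det(I_r+XX')\ne0$. This determinant is a nonzero polynomial of degree at most $2r\le q/2$. So there are at least $\frac12q^{r(r-1)}$ such pairs. For each of them, the matrix
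$$
g(X,X')=\begin{pmatrix}I_r&X\\0&I_r\end{pmatrix}\begin{pmatrix}I_r&0\\X'&I_r\end{pmatrix}\begin{pmatrix}tI_r&0\\0&I_r\end{pmatrix}
$$
multiplies the form $H$ by $t$. Hence, for every product $g=g(X_1,X_1')\cdots g(X_l,X_l')$, the matrix $M=gM_0$ is counted in \eqref{the1}.

The constant term of $g$ is $\left(\begin{smallmatrix}0&X_1\\0&I_r\end{smallmatrix}\right)$. The coefficient of $t^l$ in $g$ has the same column space as $\left(\begin{smallmatrix}I_r&X_1\\0&I_r\end{smallmatrix}\right)\left(\begin{smallmatrix}I_r\\X_1'\end{smallmatrix}\right)$. So $g$ determines $X_1$ and $X_1'$, and by induction all its factors. Also, $M$ determines $g$ up to at most two possibilities, since the column space of $M_0$ is nondegenerate and has codimension at most one. Therefore
$$
W_\varphi(T,a)\ge2^{-l-1}q^{lr(r-1)-rn(l+1)}\gg2^{-d/2n}q^{-\beta_nd}.
$$
Since $\|\varphi\|_2\ll d^{1/2}$, this proves Theorem \ref{th2}.\qed

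\section{The case of cusp forms}\label{cusp}
We prove Theorem \ref{th3}. A cusp form has compact support modulo $G(F)$; see \cite{H2}. So if $W_\varphi(T,a)\ne0$, then $E_a$ is a subbundle of one of finitely many bundles, and the hypothesis of Theorem \ref{th1} holds with $\kappa$ depending only on $\varphi$. The reduction of Section \ref{red} does not change $\|\varphi\|_\infty$, so we may assume \eqref{red3}. We claim that
\begin{equation}\label{cus1}
|W_\varphi(T,a)|\ll q^{-h/4}\|\varphi\|_\infty .
\end{equation}
Multiplying the square of \eqref{cus1} by \eqref{int3}, we then get $|W_\varphi(T,a)|^3\ll_\varphi B^dq^{-\frac{n+1}8d}$, which is the theorem.

Let $\mathfrak u$ be the algebra of strictly upper triangular global sections of $\mathcal End(E)(-\fN)$, and let $U=1+\mathfrak u$. Then $|U|=q^{h+O(1)}$. For $\gamma\in U$, we have $\mm(a^{-1}\gamma a)\in K(\fN)$, so $W_\varphi({}^t\gamma T\gamma,a)=W_\varphi(T,a)$ by \eqref{red2}. By Parseval's identity,
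$$
\sum_{T'}|W_\varphi(T',a)|^2\le\|\varphi\|_\infty^2 .
$$
It is therefore enough to show that the stabilizer of $T$ in $U$ has at most $q^{h/2+O(1)}$ elements.

The Cayley transform $\sigma\mapsto(1+\sigma)(1-\sigma)^{-1}$ is a bijection onto this stabilizer from the space
$$
\mathfrak u^-=\{\sigma\in\mathfrak u\ :\ T\sigma+{}^t\sigma T=0\}.
$$
Extend scalars to $\kk$, and filter $\mathfrak u^-$ by the order of vanishing at the point $x$ of Section \ref{higgs}. Let $\mathfrak u_l\subset Mat_n(\kk)$ be the span of the matrix units in the positions $(i,j)$, with $i<j$ and $b_j-b_i\ge l$. If $\sigma\in\mathfrak u^-$ has order $l$ at $x$, then its leading coefficient lies in $\mathfrak u_l$ and is skew-adjoint for $T_0$.

An upper triangular change of basis preserves $\mathfrak u_l$, and a suitable one turns $T_0$ into a symmetric permutation matrix. Taking adjoints then permutes the matrix units. Hence the skew-adjoint elements of $\mathfrak u_l$ form a space of dimension at most $\frac12\dim\mathfrak u_l$. We conclude that
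$$
\dim\mathfrak u^-\le\frac12\sum_{l\ge0}\dim\mathfrak u_l=\frac12\sum_{i<j}(b_j-b_i+1)=\frac h2+O(1).
$$
This proves \eqref{cus1}, and with it Theorem \ref{th3}.\qed

\end{document}
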